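\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ds}{\mathcal D_\sigma}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{The 2D Euler equations on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the 2D incompressible Euler equations have global weak solutions in every open subset of the plane, for initial vorticities in $L^p$, $1\le p\le\infty$, or of Delort type. For $p>1$, the finite energy solutions that we construct conserve energy. In a bounded, finitely connected domain, however rough, we show that every weak solution with bounded vorticity is Lagrangian. Finally, we prove that Yudovich's uniqueness theorem does not extend to arbitrary domains: in a bounded, infinitely connected domain whose boundary is smooth except at one point, a steady state with continuous vorticity is the initial value of a second solution with bounded vorticity.
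\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study an ideal fluid filling an open set $\Om\subset\R^2$. Its velocity $u$ and pressure $p$ obey
\begin{equation}\label{Euler}
\pa_tu+u\cdot\na u+\na p=0,\qquad \dv u=0,\qquad t>0,\ x\in\Om,
\end{equation}
together with
\begin{equation}\label{cond}
u|_{t=0}=u^0,\qquad u\cdot\nu|_{\pa\Om}=0,
\end{equation}
where $\nu$ is the normal vector, when there is one. We write $\om=\curl u=\pa_1u_2-\pa_2u_1$ and $u^\perp=(-u_2,u_1)$.

In smooth domains, global classical solutions go back to Wolibner \cite{Wo} (see also Kato \cite{Ka}), and Yudovich \cite{Yu} obtained existence and uniqueness for bounded vorticity. Existence persists for vorticities in $L^p$ \cite{DM}, in $L^1$ \cite{VW}, and for nonnegative measures \cite{De}. In the whole plane, recent preprints remove the sign condition by convex integration \cite{Li}, and show that uniqueness fails for unbounded vorticity \cite{Ch,Co,HQSZ}.

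For non-smooth sets, after the work of Taylor on convex domains \cite{Ta}, the most general existence results that we know of are those of G\'erard-Varet and Lacave. In \cite[Theorem 1]{GL1}, $\Om$ is a bounded simply connected domain minus finitely many connected compact obstacles of positive capacity, and $\curl u^0\in L^p$ with $p>1$. The exterior of one such obstacle is treated in \cite[Theorem 2]{GL1}, and the exterior of finitely many in \cite{GL2}, for $\curl u^0\in L^1\cap L^p$. Their proofs go through a Hodge decomposition and the $\gamma$-convergence of approximate domains. They use the finite number of obstacles and the capacity assumption.

\emph{The purpose of this paper is to remove every hypothesis on $\Om$ from the existence theorem, and to find out how much of the Yudovich theory survives.}

\medskip
The first part deals with existence. Let $\Ds(\Om)$ be the space of smooth divergence-free fields compactly supported in $\Om$. Let $\cH(\Om)$ be its closure in $L^2(\R^2)$, and $P_\Om$ the orthogonal projection onto $\cH(\Om)$. By \cite[Section III.1]{Ga}, a field $w\in L^2(\Om)$ belongs to $\cH(\Om)$ if and only if
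\begin{equation}\label{imperm}
\int_\Om w\cdot\na q=0\quad\text{for all }q\in H^1_\loc(\Om)\text{ with }\na q\in L^2(\Om).
\end{equation}
This is the weak impermeability condition of \cite{GL1}. To allow for a circulation or a uniform stream at infinity, we take $u^0\in U+\cH(\Om)$, where the background field $U$ satisfies
\begin{description}
\item[(B)] either $U=0$, or $\R^2\setminus\Om$ is compact and $U$ is a smooth divergence-free field on $\R^2$, with $\supp U\subset\Om$, $U\in W^{2,\infty}$ and $\na U\in L^2$.
\end{description}
A \emph{global weak solution} of \eqref{Euler}--\eqref{cond} is a field $u$ such that $u-U$ is weakly continuous from $[0,\infty)$ to $\cH(\Om)$ and
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Om\big(u\cdot\pa_t\varphi+(u\otimes u):\na\varphi\big)=-\int_\Om u^0\cdot\varphi(0)
\end{equation}
for all divergence-free $\varphi\in C_c^\infty([0,\infty)\times\Om)$. As in \cite{GL1}, each $\chi\in C_c^\infty(\R^2)$ with $\supp\na\chi\subset\Om$ defines a weak circulation
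\[
\Gamma_\chi(u):=-\int_\Om\chi\curl u-\int_\Om u\cdot\na^\perp\chi .
\]

\begin{theorem}\label{th1}
Let $\Om$ be any open subset of $\R^2$, let $U$ satisfy (B), and let $u^0\in U+\cH(\Om)$. Assume that $\om^0:=\curl u^0\ge-f$ in $\mathcal D'(\Om)$, for some nonnegative $f\in L^1(\Om)+L^\infty(\Om)$. Then there is a global weak solution $u$ whose vorticity $\om(t)$ is a Radon measure in $\Om$, with negative part bounded in $L^1+L^\infty$ uniformly in $t$. Moreover:
\begin{itemize}
\item[i)] If $\om^0\in L^p(\Om)$ with $1\le p\le\infty$, then $\|\om(t)\|_{L^p}\le\|\om^0\|_{L^p}$ for all $t$, and all the circulations $\Gamma_\chi(u(t))$ are constant.
\item[ii)] If $U=0$, then $\|u(t)\|_{L^2}\le\|u^0\|_{L^2}$ for all $t$. If in addition $\om^0\in L^p(\Om)$ with $1<p\le\infty$, then equality holds and $u\in C([0,\infty);L^2(\Om))$.
\end{itemize}
\end{theorem}

The assumption on $\om^0$ holds for every function in $L^p$, of any sign, and for every nonnegative measure, even of infinite mass. Theorem \ref{th1} contains the three existence theorems of \cite{GL1,GL2}; see paragraph \ref{exterior} for the exterior ones. It also covers infinitely many obstacles, Cantor sets and unbounded boundaries. For the sets of \cite{GL1}, an extension to Delort's class was sketched at the end of that paper. Energy conservation for limits of approximate solutions with $p>1$ was known on the torus \cite{CLNS} and in the plane \cite{CCS}. Our proof exhausts $\Om$ from inside and projects the velocity, instead of rebuilding it from the vorticity. No Hodge decomposition is then needed.

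\medskip
The second part concerns bounded vorticity. The velocity is then locally log-Lipschitz, so each $x\in\Om$ has a trajectory $X_t(x)$ in $\Om$, defined on a maximal interval $[0,t_x)$. The solution is called \emph{Lagrangian} if $t_x=\infty$ for almost every $x$ and $\om(t)\circ X_t=\om^0$ almost everywhere. In other words, the boundary neither absorbs nor emits vorticity. This was proved in \cite{LZ,HZ1,HZ2} under conditions on the boundary, and Han and Zlato\v s \cite{HZ2} ask whether it can fail in a singular enough domain. We show that it cannot fail in the simply connected domains that they consider, nor in any set covered by \cite[Theorem 1]{GL1}.

\begin{theorem}\label{th2}
Let $\Om$ be a bounded open set whose connected components are finitely connected. Every global weak solution with $\om\in L^\infty(\R^+\times\Om)$ is Lagrangian. In particular, $\om(t)$ and $\om^0$ have the same distribution function.
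\end{theorem}

Individual trajectories may reach the boundary \cite{KZ}, so the exceptional null set is needed.

There remains the question of uniqueness, which was left open in \cite{GL1}. It holds, for instance, in domains with acute corners \cite{LMW} and in $C^{1,\alpha}$ domains with $\alpha>1/2$ \cite{AN}. We refer to \cite{AN} for a survey. We prove that it cannot be added to Theorem \ref{th1}.

\begin{theorem}\label{th3}
There is a domain $\Om$, obtained by removing from an open disk a sequence of disjoint closed disks that converge to a point $0$ of its boundary, and a field
\[
u^0\in\cH(\Om)\cap C^\infty(\overline\Om\setminus\{0\}),\qquad\curl u^0\in C(\overline\Om),
\]
which is the initial value of two distinct global weak solutions with vorticity in $L^\infty(\R^+\times\Om)$. One of them is steady. Both are Lagrangian, and both conserve the energy and the circulation around each disk.
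\end{theorem}

To our knowledge, this is the first example of non-uniqueness in the Yudovich class with impermeable walls. We place in the fluid a sequence of smaller and smaller devices, each of which is steady if left alone. The $n$-th device turns a very weak disturbance, emitted by the $(n+1)$-th, into a disturbance of prescribed size. The response times are summable, so that a disturbance can come from the point $0$ in finite time. The picture of errors climbing through infinitely many scales goes back to Lorenz \cite{Lo}. The device is described in Section \ref{model}, and is built out of small obstacles in Section \ref{construction}.

\medskip
\emph{N.B.} A \emph{domain} is a connected open set. Velocities and vorticities are extended by zero outside the fluid. We denote by $\cK(x)=x^\perp/(2\pi|x|^2)$ the Biot--Savart kernel.

\section{Theorem \ref{th1}}

\subsection{Regularization of the data}
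Write $U=\na^\perp\Phi$ with $\Phi(0)=0$. Set $U_n:=\na^\perp(\zeta(x/n)\Phi)$, where $\zeta\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. For large $n$, $U_n\in\Ds(\Om)$. Since $|\Phi|\le C|x|$, the fields $U_n$ are uniformly bounded and
\[
\na U_n=\zeta(x/n)\na U+O(1/n)\mathbf 1_{B(0,2n)}.
\]
Thus $\na U_n$ is bounded in $L^2\cap L^\infty$. Also $\curl U_n\to\curl U$ uniformly, because $\curl U$ is Lipschitz and square integrable, hence tends to $0$ at infinity.

Let $\Om_n\Subset\Om$ be an increasing sequence of smooth open sets with union $\Om$, such that $\supp U_n\subset\Om_n$. The spaces $\cH(\Om_n)$ increase and their union is dense in $\cH(\Om)$. So $P_n:=P_{\Om_n}$ converges strongly to $P_\Om$. Let $\eta_n\ge0$ be a mollifier of radius less than $1/n$ and less than the distance from $\Om_n$ to $\R^2\setminus\Om$. We set
\[
u_n^0:=U_n+P_n\big(\eta_n*(u^0-U)\big).
\]
Then $u_n^0-U_n\to u^0-U$ in $L^2$. The field $u_n^0$ is smooth in $\overline{\Om_n}$. As $P_n$ only subtracts a gradient,
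\[
\curl u_n^0=\eta_n*\om^0+e_n\quad\text{in }\Om_n,\qquad e_n:=\curl U_n-\eta_n*\curl U\to0\ \text{ uniformly}.
\]
Let $u_n$ be the global smooth solution in $\Om_n$ with data $u_n^0$ \cite{Wo,Ka}. Its vorticity $\om_n$ is transported by a measure preserving flow. Hence
\begin{equation}\label{rearr}
\om_n(t)\ \text{is a rearrangement of }(\eta_n*\om^0)|_{\Om_n},\text{ up to an error at most }\|e_n\|_{L^\infty}.
\end{equation}
Since $\eta_n*\om^0\ge-\eta_n*f$ in $\Om_n$, the negative parts $\om_n^-(t)$ are equi-integrable on bounded sets. Finally, $w_n:=u_n-U_n\in\cH(\Om_n)\subset\cH(\Om)$ satisfies
\[
\frac12\frac d{dt}\|w_n\|_{L^2}^2=-\int\big((w_n+U_n)\cdot\na U_n\big)\cdot w_n\le C\|w_n\|_{L^2}^2+C\|w_n\|_{L^2}.
\]
So $w_n$ is bounded in $L^2$ on bounded time intervals.

\subsection{Passage to the limit}
The following lemma is a local form of Delort's theorem \cite{De}. We include a proof, based on the symmetrization of \cite{De,Sc}.

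\begin{lemma}\label{delort}
Let $u_n$ be smooth divergence-free fields in an open set $D$, converging weakly to $u$ in $L^2_\loc(D)$. Assume that the negative parts of $\om_n=\curl u_n$ are equi-integrable on compact sets. Then, for all $\varphi\in\Ds(D)$,
\[
\int(u_n\otimes u_n):\na\varphi\to\int(u\otimes u):\na\varphi .
\]
\end{lemma}

\begin{proof}
Test $|\om_n|=\om_n+2\om_n^-$ against the logarithmic cutoff between $B(x,r)$ and $B(x,\sqrt r)$. For $x$ in a compact set and small $r$, this gives
\begin{equation}\label{noconc}
\int_{B(x,r)}|\om_n|\le C|\log r|^{-1/2}+2\int_{B(x,\sqrt r)}\om_n^-,
\end{equation}
which tends to $0$ with $r$, uniformly in $n$ and $x$. Let $\chi\in C_c^\infty(D)$ equal $1$ near $\supp\varphi$. The measures $\mu_n=\chi\om_n$ are bounded, and converge weakly to $\mu=\chi\curl u$. Set $k_n=\cK*\mu_n$ and $k=\cK*\mu$. Near $\supp\varphi$, the field $u_n-k_n$ is harmonic and converges to $u-k$ in distributions, hence locally uniformly. So $k_n\rightharpoonup k$ in $L^2$ there, and it is enough to treat $k_n\otimes k_n$. We have
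\[
\int(k_n\otimes k_n):\na\varphi=\iint H\,d\mu_n\,d\mu_n,\qquad H(x,y):=\tfrac12\cK(x-y)\cdot(\varphi(x)-\varphi(y))^\perp .
\]
The function $H$ is bounded, and continuous off the diagonal. By \eqref{noconc}, the integral converges to $\iint H\,d\mu\,d\mu$. The same argument applies to the mollifications of $\mu$, whose velocities converge to $k$ strongly in $L^2(\supp\varphi)$. This identifies the limit with $\int(k\otimes k):\na\varphi$.
\end{proof}

We state the compactness step in a form that will be used again in Section \ref{construction}.

\begin{proposition}\label{compact}
Let $u_n=U_n+w_n$ be smooth Euler solutions in open sets $\Om_n$, and let each compact subset of $\Om$ lie in $\Om_n$ for large $n$. Assume that $w_n$ is bounded in $L^2(\Om)$ on bounded time intervals. Assume also that, for each $t$, the weak limit points of $w_n(t)|_\Om$ belong to $\cH(\Om)$, and the $\om_n^-(t)$ are equi-integrable on compact sets. Then, along a subsequence, $w_n(t)\rightharpoonup w(t)$ in $L^2(\Om)$ for every $t$, and $U+w$ is a global weak solution with initial value $U+w(0)$.
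\end{proposition}

\begin{proof}
For $\varphi\in\Ds(\Om)$ and large $n$, the equation shows that $t\mapsto\int w_n(t)\cdot\varphi$ is locally Lipschitz, uniformly in $n$. We apply Ascoli's theorem for a countable family of $\varphi$ that is dense in $\cH(\Om)$. Along the resulting subsequence, $w_n(t)$ has a single weak limit point $w(t)$, and $w$ is weakly continuous. We pass to the limit in \eqref{weak} by Lemma \ref{delort} at fixed $t$, and by dominated convergence in time.
\end{proof}

The proposition yields a global weak solution $u$ with initial value $u^0$.

\subsection{Vorticity and circulations}
Fix $t$. By \eqref{rearr} and the Dunford--Pettis theorem, $\om(t)\ge-f_t$ for some $f_t\ge0$ with $\|f_t\|_{L^1+L^\infty}\le\|f\|_{L^1+L^\infty}$. In particular $\om(t)$ is a Radon measure.

Let now $\om^0\in L^p$, $1\le p\le\infty$. By \eqref{rearr}, the functions $\om_n(t)$ are equi-integrable on bounded sets. They vanish outside $\Om$, so they converge to $\om(t)\mathbf 1_\Om$ weakly in $L^1_\loc(\R^2)$. The $L^p$ bound follows by lower semicontinuity. The equations in $\Om_n$ can be written
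\begin{equation}\label{lamb}
\pa_tu_n=-P_n(\om_nu_n^\perp),\qquad\pa_t\om_n+\dv(\om_nu_n)=0\ \text{ in }\mathcal D'(\R^+\times\R^2).
\end{equation}
As soon as $\supp\na\chi\subset\Om_n$, they give
\begin{equation}\label{kelvin}
\frac d{dt}\int\chi\,\om_n=\int\om_nu_n\cdot\na\chi=-\frac d{dt}\int u_n\cdot\na^\perp\chi .
\end{equation}
Integrating in time and letting $n\to\infty$, we obtain i).

\subsection{Conservation of energy}\label{energy}
Let $U=0$. The inequality in ii) follows from $\|u_n(t)\|_{L^2}=\|u_n^0\|_{L^2}\le\|u^0\|_{L^2}$. Once the energy is known to be constant, weak continuity in time implies strong continuity.

A weak solution with bounded vorticity is locally in $W^{1,q}$ for all finite $q$. So \eqref{weak} reads $\pa_tu=-P_\Om(\om u^\perp)\in L^\infty_\loc([0,\infty);L^2)$. Taking the scalar product with $u$, we see that \emph{every} such solution conserves energy. This settles $p=\infty$.

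Let $1<p<\infty$ and fix $t$. It suffices to show that $(u_n(t))$ is relatively compact in $L^2$. For $I\subset(0,\infty)$, set
\[
a_n^I:=\om_n\mathbf 1_{\{|\om_n|\in I\}},\qquad z_n^I:=P_{\R^2}\int_0^ta_n^Iu_n^\perp\,ds .
\]
By \eqref{lamb}, $u_n(t)=u_n^0-P_nz_n^{(0,\infty)}$. As $P_n$ converges strongly, we only need the compactness of $(z_n^{(0,\infty)})$. Small values of the vorticity are harmless:
\begin{equation}\label{small}
\|z_n^{(0,\eps]}\|_{L^2}\le\eps t\|u^0\|_{L^2}.
\end{equation}
Let $I=(2^j,2^{j+1}]$ with $j\in\mathbb Z$, and drop the superscript. Both $a_n$ and $|a_n|$ solve the continuity equation in \eqref{lamb}, and
\[
\|a_n(s)\|_{L^1}\le C2^{-j(p-1)},\qquad\|a_n(s)\|_{L^2}^2\le C2^{j(2-p)}.
\]
The field $z_n$ is divergence-free, with curl $g_n:=a_n(0)-a_n(t)$. So $|\widehat{z_n}|=|\widehat{g_n}|/|\xi|$. The definition of $z_n$ also gives $|\widehat{z_n}|\le Ct\|a_n(0)\|_{L^2}\|u^0\|_{L^2}$. We use the last bound for $|\xi|<1/M$, Plancherel's theorem for $|\xi|>M$, and $|\widehat{g_n}|\le C\|a_n(0)\|_{L^1}$ in between. For $M>1$, we obtain
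\begin{equation}\label{freq}
\int_{|\xi|\notin[1/M,M]}|\widehat{z_n}|^2\le CM^{-2}2^{j(2-p)},\qquad\int_{|\xi|\in[1/M,M]}|\widehat{z_n}|^2\le C2^{-2j(p-1)}\log M .
\end{equation}
For $j\ge1$, the choice $M=2^j$ yields $\|z_n\|_{L^2}\le C(2^{-jp/2}+\sqrt j\,2^{-j(p-1)})$, which is summable in $j$. In view of \eqref{small}, it remains to prove compactness for fixed $j$.

The sequence $(a_n(0))$ is tight in $L^1$, because $|a_n(0)|\le C_j|\om_n(0)|^p$ and $\om_n(0)\to\om^0$ in $L^p$. If $\theta$ is smooth, vanishes near $0$ and equals $1$ near infinity, then
\[
\Big|\frac d{ds}\int|a_n|\,\theta(x/r)\,dx\Big|\le\frac Cr\|a_n\|_{L^2}\|u_n\|_{L^2}\le\frac{C_j}r .
\]
So $(a_n(t))$ is tight too. Therefore $(\widehat{g_n})$ is bounded and equicontinuous, and $(\widehat{z_n})$ is relatively compact in $L^2(\{1/M\le|\xi|\le M\})$ for each $M$. The first bound in \eqref{freq} ends the proof of Theorem \ref{th1}.

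\subsection{The case of exterior domains}\label{exterior}
Let us check that the data of \cite[Theorem 2]{GL1} and \cite{GL2} are covered. There, $\R^2\setminus\Om$ is compact, $u^0\in L^2_\loc(\overline\Om)$ tends to $0$ at infinity, and $\om^0\in L^1\cap L^p$ for some $p\in(1,2]$. Moreover, $u^0$ satisfies \eqref{imperm} for those $q$ that vanish near infinity.

Write $u^0=\na^\perp\psi$ in $\R^2$. Set $V:=\na^\perp(\theta\psi)$, where $\theta$ is smooth, vanishes on a large ball, and equals $1$ near infinity. Then $\curl V\in L^1\cap L^p$, and $V=\cK*\curl V$ by Liouville's theorem. For a radial mollifier $\eta$ of small radius, $U:=\eta*V$ satisfies (B). The kernel $\cK-\eta*\cK$ has compact support and lies in $L^s$ for all $s<2$. By Young's inequality, $V-U\in L^2$. Thus $w:=u^0-U$ is in $L^2$, and satisfies \eqref{imperm} for $q$ vanishing near infinity. For general $q$, let $c_n$ be its mean on $\{n<|x|<2n\}$. By the Poincar\'e inequality, $\na(\zeta(x/n)(q-c_n))\to\na q$ in $L^2$. Hence $w\in\cH(\Om)$.

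\section{Theorem \ref{th2}}

We may work in one component, and so assume that $\Om$ is connected. In \cite{LZ,HZ1}, the distance to the boundary in conformal coordinates is estimated along each trajectory, which requires some regularity. We estimate its logarithm on average over all trajectories. This average is conformally invariant.

\begin{lemma}\label{lyap}
There is a smooth $\Lambda:\Om\to[0,\infty)$, tending to $+\infty$ at $\pa\Om$, such that
\[
\int_\Om|u\cdot\na\Lambda|\le C\big(\|u\|_{L^2}+\|\curl u\|_{L^1}\big)
\]
for all $u\in\cH(\Om)$ with $\curl u\in L^1(\Om)$.
\end{lemma}

\begin{proof}
We start in the unit disk $D$, with polar coordinates $(r,\theta)$. We claim that
\begin{equation}\label{disk}
\int_0^1\!\!\int_0^{2\pi}\frac{|\pa_\theta\psi|}{1-r}\,d\theta\,dr\le C\|\Delta\psi\|_{L^1(D)}\qquad\text{if }\psi\in H_0^1(D),\ \Delta\psi\in L^1(D).
\end{equation}
Such a $\psi$ is the Green potential of $-\Delta\psi$, since the difference is harmonic and lies in $W_0^{1,1}(D)$. The Green function is
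\[
G(z,y)=\frac1{4\pi}\log\Big(1+\frac{(1-|z|^2)(1-|y|^2)}{|z-y|^2}\Big).
\]
On the circle $|z|=r$, it is positive and decreases with $|z-y|$. Its total variation on this circle is thus at most twice its maximum. With $s=1-r$ and $d=1-|y|$, we get
\[
\int_0^{2\pi}|\pa_\theta G|\,d\theta\le\frac1\pi\log\frac{1-r|y|}{|r-|y||}\le\frac1\pi\log\frac{s+d}{|s-d|}.
\]
The integral of the last expression over $(0,\infty)$ against $ds/s$ is finite and independent of $d$. This proves \eqref{disk}.

We now take for $\Lambda$ a finite sum of functions $\Lambda_{\mathcal C}$, one for each component $\mathcal C$ of the complement of $\Om$ in the Riemann sphere. If $\mathcal C=\{x_0\}$, we let $\Lambda_{\mathcal C}=\log\log(A/|x-x_0|)$ with $A$ large. Its gradient is in $L^2(\Om)$.

Otherwise, let $\mathcal T$ be a conformal map from the complement of $\mathcal C$ onto $D$. Since there are finitely many components, $\mathcal T(\Om)$ contains an annulus $\mathcal A=\{r_0<|z|<1\}$. The field $u$ is the $L^2$ limit of fields $\na^\perp\psi_k\in\Ds(\Om)$. Each $\psi_k\circ\mathcal T^{-1}$ is constant near $\pa D$, and we take this constant to be $0$. By the conformal invariance of the Dirichlet integral and the Poincar\'e inequality, $u=\na^\perp(\psi\circ\mathcal T)$ in $\mathcal T^{-1}(\mathcal A)$, where
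\[
\psi|_{\pa D}=0,\qquad\|\psi\|_{H^1(\mathcal A)}\le C\|u\|_{L^2},\qquad\|\Delta\psi\|_{L^1(\mathcal A)}\le\|\curl u\|_{L^1}.
\]
Let $\zeta\ge0$ be smooth, equal to $1$ near $\pa D$ and to $0$ near $\{|z|\le r_0\}$. Set $\ell=-\zeta\log(1-|z|)$ and $\Lambda_{\mathcal C}=\ell\circ\mathcal T$. A change of variables gives
\[
\int_\Om|u\cdot\na\Lambda_{\mathcal C}|=\int_{\mathcal A}|\na^\perp\psi\cdot\na\ell| .
\]
Away from $\pa D$, $\na\ell$ is bounded. Near $\pa D$, we apply \eqref{disk} to $\zeta\psi$.
\end{proof}

Let $u$ be as in Theorem \ref{th2}. By Proposition \ref{transport} in the appendix, $X_t$ is injective and measure preserving where it is defined. Hence, for every $t_1>0$,
\begin{equation}\label{fubini}
\int_\Om\int_0^{\min(t_1,t_x)}\Big|\frac d{dt}\Lambda(X_t(x))\Big|\,dt\,dx\le\int_0^{t_1}\!\!\int_\Om|u\cdot\na\Lambda|<\infty .
\end{equation}
If $t_x\le t_1$, the trajectory leaves every compact subset of $\Om$, and the inner integral on the left is infinite. So $t_x=\infty$ almost everywhere. As $|\Om|<\infty$, the range of $X_t$ has full measure. Proposition \ref{transport} gives $\om(t)\circ X_t=\om^0$, and Theorem \ref{th2} is proved.

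\section{Theorem \ref{th3}: study of a model problem}\label{model}

In this section there are no obstacles. A scalar $\varpi$ is transported by $\na^\perp\Psi+v$, where $\Psi$ is a given stream function and $v$ is a small drift. Initially $\varpi$ is a function of $\Psi$, so that nothing happens if $v=0$.

The scalar runs around a loop containing two special zones. In the first one, it travels in thin fast lanes. Any transverse drift pushes it out of these lanes and slows it down, which starves the second zone. Furthermore, the sign of $\varpi$ oscillates so fast that its local average vanishes, except in the second zone. This has two effects. The starvation changes the averaged vorticity by a fixed amount. And $v$ is essentially harmonic in the first zone, so the response of the device cannot cancel there the drift that caused it.

\subsection{Definition of the flow}
We fix the constants
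\[
L=10^4,\qquad K=10^6,\qquad T=K^2,\qquad R=100\,T,
\]
and the rectangles
\[
\cR=(-10T,10T)\times(-4,4),\qquad\cO=[0,3T]\times[-2,2].
\]
Let $\overline\Psi\in C_c^\infty(B(0,R/4))$ equal $10-x_2$ on $\cR$, and have no critical value in $[8,12]$. One can take $\overline\Psi=q_1(x_1)q_2(x_2)$, where $q_1,q_2\ge0$ have maxima $1$ and $15$, and no other positive critical value. We also fix smooth functions of one variable, with values in $[0,1]$:
\begin{itemize}
\item $a$ is supported in $(-3T-2,-1)$ and equals $1$ on $[-3T,-2]$;
\item $b$ is supported in $(0,L+2)$ and equals $1$ on $[1,L+1]$;
\item $\chi$ is supported in $(-4,4)$ and equals $1$ on $[-3,3]$;
\item $\beta$ is supported in $(-1,1)$, and $\int\beta\ge1$;
\item $g$ is $1$-periodic, supported in $[\frac14,\frac34]+\mathbb Z$, with mean at least $\frac14$.
\end{itemize}
Finally, let $f$ be a smooth $1$-periodic function with $1+f'>0$, such that $s\mapsto s+f(s)$ maps an interval of length $1/T$ onto $[\frac14,\frac34]$. Then
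\begin{equation}\label{lanes}
\int_0^1g(s+f(s))\,ds\le1/T .
\end{equation}
For $0<\tau\le\eps\ll1$, we define $\Psi$, $F$ and $\varpi^0$ by
\begin{gather*}
\Psi:=\overline\Psi-\chi(x_2)\Big(\eps\,a(x_1)f(x_2/\eps)-\frac\tau2\,b(x_1)\sin(x_2/\tau)\Big),\\
F(10-s):=\beta(s)\,g(s/\eps)\cos(s/\tau),\qquad\varpi^0:=F(\Psi).
\end{gather*}
Note that $|F|\le1$, and that $\na\Psi$ is bounded independently of $\eps$ and $\tau$. In $\cR\cap\{|x_2|\le3\}$,
\begin{equation}\label{speed}
\na^\perp\Psi=\Big(1+a(x_1)f'(x_2/\eps)-\tfrac12b(x_1)\cos(x_2/\tau),\ O(\eps)\Big),
\end{equation}
and the first component is positive.

Let $W$ be a bounded domain containing $B(0,3R)$. We call \emph{drift} a divergence-free field $v$ on $[0,T]\times W$ such that
\begin{equation}\label{drift}
\|v\|_{L^\infty(0,T;L^2(W))}+\|\pa_tv\|_{L^\infty(0,T;L^2(W))}+\|\curl v\|_{L^\infty}\le\mu .
\end{equation}
By Proposition \ref{interior}, drifts are uniformly log-Lipschitz on compact subsets of $W$. They thus form a compact set for locally uniform convergence on $[0,T]\times W$. We fix $\mu>0$ so small that
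\[
|v|\le\nu_0:=\big(10T(1+\|\na\overline\Psi\|_{L^\infty})\big)^{-1}\quad\text{in }B(0,2R).
\]
Given a drift, let $X_t$ be the flow of $\na^\perp\Psi+v$. Trajectories issued from $B(0,R/2)$ stay in $B(0,3R/4)$ up to time $T$. We define $\varpi(t)$ by $\varpi(t)\circ X_t=\varpi^0$ on $B(0,R/2)$, and by $\varpi(t)=0$ outside $X_t(B(0,R/2))$.

The output of the device is measured with the harmonic function
\[
h(x):=e^{-x_1/L}\cos(x_2/L).
\]
Let $h^*$ satisfy $\na h^*=\na^\perp h$, and let $\zeta\in C_c^\infty(B(0,3R))$ equal $1$ near $\overline{B(0,2R)}$. The field $\Theta:=\na^\perp(\zeta h)-\na(\zeta h^*)$ has zero mean and is supported in $\{2R<|x|<3R\}$. For divergence-free $v$,
\begin{equation}\label{Theta}
\int v\cdot\Theta=-\int\zeta h\curl v .
\end{equation}

\subsection{Choice of the fine scale}
Let $\Sigma:=\{|\overline\Psi-10|\le3/2\}$. For small $\eps$, it contains $\supp\varpi^0$. Along a trajectory,
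\[
\Big|\frac d{dt}\overline\Psi(X_t)\Big|=\big|\na\overline\Psi\cdot(\na^\perp(\Psi-\overline\Psi)+v)\big|\le C\eps+\frac1{10T},
\]
because $\na\overline\Psi=(0,-1)$ on the support of $\Psi-\overline\Psi$. Hence, for small $\eps$ and $t\le T$, trajectories issued from $\Sigma$ satisfy $|\overline\Psi-10|<2$. Inside $\cR$, this means $|x_2|<2$. If moreover $x_1\ge-1$, their horizontal speed lies in $[1/3,2]$, by \eqref{speed}. Consequently,
\begin{equation}\label{trap}
\text{a trajectory from $\Sigma$ that meets $Z:=[0,L+2]\times[-4,4]$ then stays in $\cO$ up to time $T$.}
\end{equation}

\begin{lemma}\label{invisible}
For each small $\eps$, there is $\tau=\tau(\eps)\in(0,\eps]$ such that $\int_\cO h\varpi^0\ge90$ and
\[
\Big|\int\varpi(t)\varphi\Big|\le\eps\|\varphi\|_{W^{1,\infty}}
\]
for all drifts, all $t\in[0,T]$, and all $\varphi\in W^{1,\infty}(\R^2)$ vanishing on $\cO$.
\end{lemma}

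\begin{proof}
Define $\widetilde\Psi$ and $\widetilde X_t$ as above, with the same drift but with $b$ replaced by $0$. They do not depend on $\tau$, and \eqref{trap} holds for $\widetilde X_t$ too. The trajectories $X_t(x)$ and $\widetilde X_t(x)$ coincide until they meet $Z$, and $\Psi=\widetilde\Psi$ outside $Z$. By \eqref{trap}, those that have met $Z$ do not contribute to either integral in
\[
\int\varpi(t)\varphi=\int_\Sigma F(\Psi)\,\varphi\circ X_t=\int_\Sigma F(\widetilde\Psi)\,\varphi\circ\widetilde X_t .
\]
Fix $\eps$. The functions $\varphi\circ\widetilde X_t$ with $\|\varphi\|_{W^{1,\infty}}\le1$ form a relatively compact subset of $C(\Sigma)$, since the velocities are uniformly log-Lipschitz. Also, $\widetilde\Psi$ has no critical point in $\{|\widetilde\Psi-10|\le1\}$. So $F(\widetilde\Psi)\to0$ weakly* as $\tau\to0$, by the Riemann--Lebesgue lemma. This gives the second property for small $\tau$.

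In $\cO$, we have $10-\Psi=x_2-\frac\tau2b\sin(x_2/\tau)$. As $\tau\to0$, $\varpi^0$ thus converges weakly* in $\cO$ to $\beta(x_2)g(x_2/\eps)c(x_1)$, where
\[
c=\frac1{2\pi}\int_0^{2\pi}\cos\big(s-\tfrac b2\sin s\big)\,ds=\frac1{2\pi}\int_0^{2\pi}\sin s\,\sin\big(\tfrac b2\sin s\big)\,ds\ge\frac b{2\pi}.
\]
We have $\cos(x_2/L)\ge1/2$ in $\cO$, and $\int_1^{L+1}e^{-x_1/L}dx_1\ge L/2$. Therefore
\[
\lim_{\eps\to0}\lim_{\tau\to0}\int_\cO h\varpi^0\ge\frac14\cdot\frac12\cdot\frac1{2\pi}\cdot\frac L2>99 .\qedhere
\]
\end{proof}

From now on, $\tau=\tau(\eps)$.

\subsection{Amplification}
In the next statement $\Theta'$ may be huge, that is, the input may be arbitrarily weak.

\begin{proposition}\label{ampli}
Let $\gamma>0$, and let $\Theta'\in C_c^\infty(W\setminus\cO;\R^2)$ have zero mean. If $\eps$ is small enough, every drift such that
\[
\curl v=\gamma(\varpi-\varpi^0)\ \text{ in }[0,T]\times W,\qquad\int v(t)\cdot\Theta'\ge1\ \text{ for }t\in[1,K],
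\]
satisfies $\gamma^{-1}\int v(t)\cdot\Theta\ge2$ for all $t\in[K,T]$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(v_\eps,\varpi_\eps)$ along a sequence $\eps\to0$. The functions $\varpi_\eps$ and $|\varpi_\eps|$ solve continuity equations with uniformly bounded velocities. After extraction, $v_\eps\to v$ locally uniformly on $[0,T]\times W$, and
\[
\varpi_\eps(t)\rightharpoonup\overline\varpi(t),\qquad|\varpi_\eps(t)|\rightharpoonup\rho(t)\qquad\text{weakly*, for every }t .
\]
The limits are weakly* continuous in time, and $|\overline\varpi|\le\rho\le1$. By Lemma \ref{invisible}, $\overline\varpi(t)$ is supported in $\cO$ for every $t\in[0,T]$. So \eqref{Theta} yields
\begin{equation}\label{out}
S(t):=\gamma^{-1}\int v(t)\cdot\Theta=\int_\cO h\,(\overline\varpi(0)-\overline\varpi(t))\ge90-\int_\cO e^{-x_1/L}\rho(t).
\end{equation}
We shall prove that $S\ge59$ on $[K,T]$. By uniform convergence, this will be a contradiction.

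\medskip
\emph{a) Active times.} In the connected set $W\setminus\cO$, the field $v(t)$ is divergence-free and curl-free, so $v_1-iv_2$ is holomorphic. We call $t$ \emph{active} if $v(t)$ is not constant in $W\setminus\cO$. In that case $v_2(t)$ is a nonzero real analytic function, hence $v_2(t)\ne0$ almost everywhere in $W\setminus\cO$. Active times form an open subset of $[0,T]$. Since $\Theta'$ and $\Theta$ have zero mean, this set contains $[1,K]$ and every $t$ with $S(t)\ne0$.

\medskip
\emph{b) The horizontal flux.} For $|x_1|<10T$, let $m:=\int_{-2}^2\rho\,dx_2$, and let $j(t,x_1)$ be a weak* limit of
\[
\int_{-2}^2|\varpi_\eps|\,(-\pa_2\Psi+v_{\eps,1})\,dx_2 .
\]
In $\cR$, $\varpi_\eps$ vanishes for $|x_2|\ge2$. Hence $\pa_tm+\pa_1j=0$. Clearly $0\le m\le4$. Since $-\pa_2\Psi$ is positive, with integral $4+O(\eps)$ over $[-2,2]$, we also have $|j|\le5$. By \eqref{lanes}, $m(0,\cdot)\le4/T$ on $[-3T,-2]$. It follows that $\int_{-3T}^0m(0)\le20$, and then
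\begin{equation}\label{mass}
\int_{-3T}^0m(1,x_1)\,dx_1\le30 .
\end{equation}
We claim that
\begin{equation}\label{cone}
m/3\le j\le2m\quad\text{for almost every $(t,x_1)$ with $t$ active}.
\end{equation}
For $x_1>-1$, this holds at all times by \eqref{speed}. For $x_1<0$, we use an oscillating test function, as in homogenization theory. Let $q$ be a weak* limit of $|\varpi_\eps|f'(x_2/\eps)$ in $\mathcal U:=(0,T)\times(-10T,0)\times(-3,3)$. We test the equation for $|\varpi_\eps|$ against $\eps f(x_2/\eps)\varphi$, with $\varphi\in C_c^\infty(\mathcal U)$. By \eqref{speed},
\[
\int_{\mathcal U}|\varpi_\eps|\,f'(x_2/\eps)\,v_{\eps,2}\,\varphi=O(\eps).
\]
Thus $qv_2=0$, and by a), $q=0$ almost everywhere at active times. There we get
\[
j=\int_{-2}^2\big((1+v_1)\rho+aq\big)\,dx_2=\int_{-2}^2(1+v_1)\rho\,dx_2 .
\]
As $|v_1|\le\nu_0$, this proves \eqref{cone}.

\medskip
\emph{c) Starvation.} Let $t_1\in[K,T]$, and assume that all times in $[1,t_1)$ are active. Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $t\in[1,t_1]$, set
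\[
\varphi(t,x_1):=\min\big\{1,e^{-(x_1+(t_1-t)/3)/L}\big\}\;\theta\big(x_1+2(t_1-t)\big)\;\theta(3T-x_1).
\]
This Lipschitz function is supported in $-3T<x_1<4T$. Each of its three nonnegative factors is nonincreasing in the direction $\pa_t+c\,\pa_1$, for every $c\in[1/3,2]$. By \eqref{cone}, $m\,\pa_t\varphi+j\,\pa_1\varphi\le0$. Using \eqref{mass}, we find
\[
\int_0^{3T}e^{-x_1/L}m(t_1)\le\int\varphi(t_1)m(t_1)\le\int\varphi(1)m(1)\le30+4Le^{-(K-1)/(3L)}\le31 .
\]
By \eqref{out}, $S(t_1)\ge59$. In particular $t_1$ is active. So there is no first inactive time in $[K,T]$, and $S\ge59$ on the whole interval.
\end{proof}

\section{Theorem \ref{th3}: construction of the domain}\label{construction}

The field $\na^\perp\Psi$ is not an Euler flow with vorticity proportional to $\varpi^0$. The missing vorticity will be supplied by the circulations around many small obstacles, which are frozen by Kelvin's theorem. We rely on two known effects, and prove the versions that we need. Small holes on which a function is prescribed can pin it everywhere, as in the crushed ice problem \cite{RT}. On the other hand, sparse small obstacles act on an ideal flow only through their circulations; see \cite{ILL,BLM}.

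\subsection{Geometry}
Let $Q:=B((0,1),1)$. For $n\ge1$ and $s>0$, set
\[
r_n:=K^{-n},\quad\lambda_n:=r_n/R,\quad z_n:=(0,10r_n),\quad B_n(s):=B(z_n,sr_n),\quad J_n:=[K\lambda_n,T\lambda_n].
\]
The disks $B_n(5)$ are disjoint subsets of $Q$. The \emph{variables of level $n$} are $\hat x=(x-z_n)/\lambda_n$ and $\hat t=t/\lambda_n$; velocities are not rescaled. In these variables, $J_{n+1}$ and $J_n$ become $[1,K]$ and $[K,T]$. The domain
\[
W_n:=B(z_n,10r_n-r_{n+1})\setminus\overline{B_{n+1}(2)}
\]
becomes a fixed domain $W\supset B(0,3R)$. Note that $W_n$ contains $B_{n+1}(3)\setminus\overline{B_{n+1}(2)}$, and meets no $B_k(5/4)$ with $k\ne n$. Moreover,
\begin{equation}\label{moat}
\text{the $\tfrac12r_{n+1}$-neighborhood of $\pa W_n$ lies in $Q\setminus\textstyle\bigcup_kB_k(5/4)$}.
\end{equation}

Let $\kappa\in(0,1]$, to be fixed in paragraph \ref{seed}. Set $\kappa_n:=\kappa/n$, $\gamma_n:=\kappa_n\lambda_n$, and
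\[
S_n[v]:=\gamma_n^{-1}\int v(z_n+\lambda_n\hat x)\cdot\Theta(\hat x)\,d\hat x .
\]
In the variables of level $n$, $S_{n+1}[v]=\int v\cdot\Theta_n'$ for some $\Theta_n'\in C_c^\infty(W\setminus\cO;\R^2)$ of zero mean. Proposition \ref{ampli}, applied to $\gamma_n$ and $\Theta_n'$, provides a value $\eps=\eps_n$. With the corresponding $\Psi$ and $F$, we set
\[
\Psi_n(x):=\lambda_n\Psi(\hat x),\qquad F_n(s):=\kappa_nF(s/\lambda_n).
\]
Thus $\supp\Psi_n\subset B_n(1/4)$, $\supp F_n\subset[9\lambda_n,11\lambda_n]$ and $|F_n|\le\kappa_n$. The gradients $\na\Psi_n$ are uniformly bounded.

The \emph{obstacles of level $n$} are the closed disks of radius $\delta^2$ centered at the points $y\in\delta\mathbb Z^2\cap B_n(1)$. The parameter $\delta=\delta_n<\lambda_n$ will be subject to two smallness conditions. Let $\Om_N$ be the disk $Q$ minus the obstacles of levels $1,\dots,N$, and let $\Om$ be $Q$ minus all obstacles. These are domains, and $\Om_N$ is smooth.

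Let $\vartheta\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$. For $\xi\in C_c^\infty(W_n)$, set
\[
\xi^\delta(x):=\xi(x)+\sum_y\vartheta\Big(\frac{x-y}{\delta^2}\Big)\big(\xi(y)-\xi(x)\big),
\]
the sum being over the centers of level $n$. This function is constant on each obstacle, and $\|\na\xi^\delta\|_{L^\infty}\le C\|\na\xi\|_{L^\infty}$. It differs from $\xi$ by $O(\delta^2)$, on a set of measure $O(\delta^2)$. So $\xi^\delta\to\xi$ as $\delta\to0$, uniformly and in $W^{1,q}$ for all finite $q$.

\subsection{The steady solutions}

\begin{lemma}\label{pin}
Fix $n$. Let $(\psi_\delta)$ be a family of continuous functions, bounded in $H^1(B_n(1))$. Assume that $\psi_\delta=\Psi_n^\delta$ on the obstacles, and that $|\Delta\psi_\delta|\le1$ in the rest of $B_n(1)$. Then, as $\delta\to0$, $\psi_\delta\to\Psi_n$ in $H^1_\loc(B_n(1))$ and locally uniformly.
\end{lemma}

\begin{proof}
The function $w=\psi_\delta-\Psi_n^\delta$ vanishes on the obstacles. On a square of side $\delta$ centered at an obstacle, the Poincar\'e inequality reads $\|w\|_{L^2}\le C\delta|\log\delta|^{1/2}\|\na w\|_{L^2}$. So $w\to0$ strongly in $L^2_\loc$ and weakly in $H^1_\loc$. For $\xi\in C_c^\infty(B_n(1))$, we have
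\[
\Big|\int\na\psi_\delta\cdot\na(\xi^2w)\Big|\le\int\xi^2|w|\to0,\qquad\int\na\Psi_n^\delta\cdot\na(\xi^2w)\to0 .
\]
Subtracting, we get $\int\xi^2|\na w|^2\to0$.

For small $\delta$, the functions $w_\pm:=(\pm(\psi_\delta-\Psi_n)-\delta)^+$ vanish near the obstacles. By Kato's inequality, $\Delta w_\pm\ge-A$ in all of $B_n(1)$, with $A=1+\|\Delta\Psi_n\|_{L^\infty}$. Hence $w_\pm(x)$ is at most $Ar^2$ plus the mean of $w_\pm$ over $B(x,r)$. We let $\delta\to0$, then $r\to0$.
\end{proof}

Let $G_n$ be the primitive of $F_n$ vanishing at $0$. It is bounded. By the direct method, the functional
\[
\int_{\Om_N}\Big(\frac12|\na\psi|^2+\sum_{n\le N}\mathbf 1_{B_n(1/2)}G_n(\psi)\Big)
\]
has a minimizer $\psi_N$ in $\sum_{n\le N}\Psi_n^{\delta_n}+H_0^1(\Om_N)$. It is continuous on $\overline Q$, and
\begin{equation}\label{steady}
\Delta\psi_N=\overline\om_N:=\sum_{n\le N}\mathbf 1_{B_n(1/2)}F_n(\psi_N)\quad\text{in }\Om_N .
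\end{equation}
As $|\overline\om_N|\le1$, the energy estimate gives $\|\psi_N\|_{H^1(Q)}\le E$. The constant $E$ does not depend on $N$, $\kappa$, $(\eps_n)$ or $(\delta_n)$. By Lemma \ref{pin}, if $\delta_n$ is small enough, then for all $N\ge n$ and all values of the other $\delta_k$,
\begin{equation}\label{first}
|\psi_N|\le\kappa\lambda_n\quad\text{in }B_n(3/4)\setminus B_n(1/4).
\end{equation}
This is our first condition on $\delta_n$, assumed from now on for all $n$.

Both $F_n(\psi_N)$ and $G_n(\psi_N)$ then vanish near $\pa B_n(1/2)$. So $\psi_N$ is smooth in $\overline{\Om_N}$. The field $\overline u_N:=\na^\perp\psi_N$ is tangent to the boundary, and $\overline\om_N\overline u_N^\perp=-\na\sum_{n\le N}\mathbf 1_{B_n(1/2)}G_n(\psi_N)$. Hence \emph{$\overline u_N$ is a steady Euler flow in $\Om_N$.} Outside the disks $B_n(1/2)$, $n\le N$, the function $\psi_N$ is harmonic in the fluid, and vanishes on the obstacles and on $\pa Q$. By \eqref{first} and the maximum principle,
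\begin{equation}\label{barrier}
|\psi_N|\le\kappa x_2\quad\text{in }Q\setminus\bigcup_{n\le N}B_n(1/2).
\end{equation}

\subsection{The perturbed solutions}\label{seed}
We add a small vortex at level $N+1$, where $\Om_N$ has no obstacle. Fix $\sigma\in C_c^\infty(B(0,1))$ with $0\le\sigma\le1$ and $\int\sigma=2$. Set
\[
\sigma_N(x):=-\kappa_{N+1}\,\sigma\big((x-z_{N+1})/\lambda_{N+1}\big).
\]
Let $V_N$ be the space of functions in $H_0^1(Q)$ that are constant on each obstacle of $\Om_N$. Define $\phi_N^0\in V_N$ by $\int\na\phi_N^0\cdot\na\xi=-\int\sigma_N\xi$ for all $\xi\in V_N$. Let $u_N$ be the smooth Euler solution in $\Om_N$ with data $\overline u_N+\na^\perp\phi_N^0$, and let $\om_N$ be its vorticity. We write
\[
v_N:=u_N-\overline u_N=\na^\perp\phi_N,\qquad\phi_N(t)\in V_N .
\]
Since $\om_N(0)=\overline\om_N+\sigma_N$, the computation \eqref{kelvin} shows that
\begin{equation}\label{BS}
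\int\na\phi_N(t)\cdot\na\xi=-\int(\om_N(t)-\overline\om_N)\,\xi\qquad\text{for all }\xi\in V_N,\ t\ge0 .
\end{equation}

In the rest of this paragraph, $C$ does not depend on $n$, $N$, $\kappa$, $(\eps_k)$ or $(\delta_k)$. We have $|\om_N|\le\kappa$ and $\|v_N(0)\|_{L^2}\le C\|\sigma_N\|_{L^2}\le C\kappa r_{N+1}$. By \eqref{lamb} and the conservation of energy,
\begin{equation}\label{L2}
\|\pa_tv_N\|_{L^2}\le C\kappa,\qquad\text{hence}\qquad\|v_N(t)\|_{L^2}\le C\kappa r_n\quad\text{for }t\le r_n,\ n\le N+1 .
\end{equation}
Let $n\le N$. In the neighborhood \eqref{moat}, we bound $v_N$ by \eqref{L2} and Proposition \ref{interior}. We bound $\overline u_N$ there by \eqref{barrier} and the gradient estimate for harmonic functions. As $r_n/r_{n+1}=K$ is fixed, we obtain
\[
|u_N(t,x)|\le C\kappa\quad\text{if }t\le r_n\text{ and }d(x,\pa W_n)\le r_{n+1}/4 .
\]
In the same way, $|u_N|\le C\kappa$ in $B_{N+1}(4)$ for $t\le r_{N+1}$. Recall that $T\lambda_n\le r_n$. We can therefore fix $\kappa$ so small that the following three properties hold for all $n\le N$.
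\begin{description}
\item[(P1)] No particle with nonzero vorticity reaches $\pa W_n$ during $[0,T\lambda_n]$. On this interval, $\int_{W_n}|\om_N(t)|$ is thus constant, and $|\om_N|\le\kappa_n$ in $W_n$.
\item[(P2)] In the variables of level $n$, the first two terms of \eqref{drift}, for $v=v_N$, add up to at most $\mu/2$. Moreover $2\gamma_n\le\mu/2$.
\item[(P3)] During $[0,T\lambda_{N+1}]$, the only vorticity in $B_{N+1}(3)$ comes from $\sigma_N$, and it stays in $B(z_{N+1},2\lambda_{N+1})$.
\end{description}
Since $h\ge1/2$ on $B(0,2)$, (P3) and \eqref{Theta} give
\begin{equation}\label{start}
S_{N+1}[v_N(t)]\ge1\quad\text{for }t\in J_{N+1}.
\end{equation}

\subsection{From one level to the next}
Here is the second condition on $\delta_n$. It is essential that it does not involve the other $\delta_k$.

\begin{lemma}\label{step}
For each $n$ there is $\delta_n^*>0$ with the following property. If $\delta_n\le\delta_n^*$, then for all $N\ge n$ and all values of the other $\delta_k$ satisfying the first condition,
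\[
S_{n+1}[v_N]\ge1\ \text{ on }J_{n+1}\quad\Longrightarrow\quad S_n[v_N]\ge1\ \text{ on }J_n .
\]
\end{lemma}

\begin{proof}
Fix $n$. Suppose that the implication fails for a sequence of configurations with $\delta=\delta_n\to0$. The integer $N$ and the other $\delta_k$ may vary along the sequence, and we drop the index $N$. The functions $\om$ and $|\om|$ are bounded, and solve the continuity equation in $Q$ with velocities bounded in $L^2$. Using also \eqref{L2}, we extract a subsequence such that, for every $t\in[0,T\lambda_n]$,
\[
\phi(t)\rightharpoonup\phi_*(t)\ \text{ in }H_0^1(Q),\qquad\om(t)\rightharpoonup\om_*(t),\quad|\om(t)|\rightharpoonup\rho_*(t)\ \text{ weakly* in }L^\infty(Q).
\]
The limits are weakly continuous in time. By Lemma \ref{pin}, $\overline u\to\na^\perp\Psi_n$ in $L^2_\loc(B_n(1))$ and $\overline\om\to F_n(\Psi_n)$ in $L^1(W_n)$. Also, $\om(0)=\overline\om$ in $W_n$.

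Let $\xi\in C_c^\infty(W_n)$. Both $\xi^\delta$ and $\xi^\delta\phi(t)$ are admissible in \eqref{BS}. The first choice gives
\begin{equation}\label{limBS}
\Delta\phi_*(t)=\om_*(t)-F_n(\Psi_n)\quad\text{in }W_n .
\end{equation}
Since $\phi(t)\to\phi_*(t)$ in $L^4$ and $\xi^\delta\to\xi$ in $W^{1,4}$, the second choice gives
\[
\int\xi^\delta|\na\phi|^2\to-\int\phi_*\na\xi\cdot\na\phi_*-\int(\om_*-F_n(\Psi_n))\,\xi\phi_*=\int\xi|\na\phi_*|^2 .
\]
Hence $v(t)\to v_*(t):=\na^\perp\phi_*(t)$ strongly in $L^2_\loc(W_n)$. By (P1), (P2) and \eqref{limBS}, $v_*$ is a drift in the variables of level $n$.

We can now pass to the limit in the continuity equations in $B_n(1)$. There, $\om_*$ and $\rho_*$ are transported by $\na^\perp\Psi_n+v_*$, with initial values $F_n(\Psi_n)$ and $|F_n(\Psi_n)|$. By Proposition \ref{transport}, they are constant along the trajectories issued from $B_n(1/2)$, which stay in $B_n(3/4)$. By (P1), $\int_{W_n}\rho_*(t)=\int|F_n(\Psi_n)|$. So these trajectories carry all the mass of $\rho_*$ in $W_n$. As $|\om_*|\le\rho_*$, the function $\om_*$ vanishes in the rest of $W_n$.

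In the variables of level $n$, we have shown that $\om_*=\kappa_n\varpi$, where $\varpi$ is the scalar associated with the drift $v_*$. Thus \eqref{limBS} reads $\curl v_*=\gamma_n(\varpi-\varpi^0)$. Moreover, $S_{n+1}[v_*]\ge1$ on $J_{n+1}$. By the choice of $\eps_n$, Proposition \ref{ampli} gives $S_n[v_*]\ge2$ on $J_n$. But $S_n[v]\to S_n[v_*]$ uniformly in time, by \eqref{L2}. This is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}
We fix a sequence $(\delta_n)$ satisfying both conditions. This defines $\Om$. By \eqref{start}, Lemma \ref{step} and descending induction,
\begin{equation}\label{cascade}
S_n[u_N(t)-\overline u_N]\ge1\qquad\text{for all }n\le N,\ t\in J_n .
\end{equation}

We let $N\to\infty$. The velocities are bounded in $L^2$, and the vorticities in $L^\infty$. To apply Proposition \ref{compact} with $U=0$, we must check that a weak limit $w$ in $L^2(\Om)$ of fields $w_N\in\cH(\Om_N)$ satisfies \eqref{imperm}. By truncation, we may assume that $q$ is bounded. Let $\zeta_k$ be logarithmic cutoffs vanishing near $0$, with $0\le\zeta_k\le1$, $\zeta_k\to1$ away from $0$, and $\|\na\zeta_k\|_{L^2}\to0$. For large $N$, the sets $\Om_N$ and $\Om$ coincide near $\supp\zeta_k$, so $\int w_N\cdot\na(\zeta_kq)=0$. Letting $N\to\infty$, then $k\to\infty$, we get \eqref{imperm}.

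Along a subsequence, $\overline u_N$ thus converges weakly to a steady weak solution $u^0$, and $u_N(t)\rightharpoonup u(t)$, where $u$ is a global weak solution. Both vorticities are bounded by $\kappa$. Since $\|v_N(0)\|_{L^2}\to0$, we have $u(0)=u^0$. By \eqref{cascade}, $S_n[u(t)-u^0]\ge1$ on $J_n$ for every $n$. Hence
\[
u(t)\ne u^0\qquad\text{for all }t\in\bigcup_nJ_n=(0,T\lambda_1].
\]

It remains to check the additional properties. Elliptic estimates for \eqref{steady} show that $u^0$ is smooth in $\overline\Om\setminus\{0\}$. Its vorticity is at most $\kappa/n$ in modulus in $B_n(1/2)$, and vanishes outside these disks. So it is continuous at $0$ too. The energy is conserved by paragraph \ref{energy}. Passing to the limit in \eqref{BS}, with $\xi$ a cutoff around one disk, we see that $u(t)$ and $u^0$ have the same circulation around it.

Finally, $\Lambda=\log\log(10/|x|)$ has its gradient in $L^2(\Om)$. By \eqref{fubini}, for either solution, almost every trajectory stays away from $0$ on bounded time intervals. Away from $0$ the boundary is smooth, so the velocity is log-Lipschitz up to the boundary and tangent to it. Such a trajectory therefore cannot reach $\pa\Om$. By Proposition \ref{transport}, both solutions are Lagrangian. This proves Theorem \ref{th3}.

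\section{Final remarks}

\subsection{Domain continuity}
The convergence results of \cite{GL1,GL2}, like Proposition \ref{compact}, hold up to a subsequence. For general sets this cannot be avoided. Indeed, $\overline u_N$ and $u_N$ are smooth flows in the same smooth domain $\Om_N$. Their initial velocities are asymptotically equal in $L^2$, and their initial vorticities in $L^\infty$. Yet they have different limits.

\subsection{Open questions}
Theorem \ref{th3} uses infinitely many obstacles, and the circulations around them, in an essential way. It does not decide whether Yudovich solutions are unique in rough simply connected domains. By Theorem \ref{th2}, a counterexample there could not come from vorticity emitted by the boundary. We also do not know whether Theorem \ref{th2} holds in all infinitely connected domains when trajectories are suitably continued through the boundary, nor whether the energy equality in Theorem \ref{th1} extends to $p=1$.

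\appendix
\section{Fields with bounded curl}

We recall two classical facts. The first one follows by writing $v$ as the sum of $\cK*(\mathbf 1_{B(x,2r)}\curl v)$ and a harmonic field.

\begin{proposition}\label{interior}
If $v$ is divergence-free in $B=B(x,2r)$, then
\[
\|v\|_{L^\infty(B(x,r))}\le C\big(r^{-1}\|v\|_{L^2(B)}+r\|\curl v\|_{L^\infty(B)}\big).
\]
For fixed $r$, the right-hand side also controls the log-Lipschitz norm of $v$ in $B(x,r)$, and its $W^{1,q}$ norm there for each finite $q$.
\end{proposition}

\begin{proposition}\label{transport}
Let $D$ be open. Let $v$ be a divergence-free field on $[0,t_1]\times D$, with $v$ and $\curl v$ locally bounded in $D$, uniformly in time. Then maximal trajectories in $D$ are unique, and the flow $X_t$ is injective and measure preserving on the open set $D_t$ where it is defined. Every bounded, weakly* continuous solution of $\pa_t\rho+\dv(\rho v)=0$ in $(0,t_1)\times D$ satisfies $\rho(t)\circ X_t=\rho(0)$ almost everywhere in $D_t$.
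\end{proposition}

The statements on the flow come from Osgood's theorem. For the last one, mollify $\rho$ in space. By the commutator lemma \cite[Lemma II.1]{DL}, the mollified function solves the transport equation up to an error that tends to $0$ in $L^1([0,t_1];L^1_\loc(D))$. One then integrates along the trajectories issued from a compact subset of $D_t$. See also \cite[Lemma 3.1]{HZ1}.

\end{document}
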